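# When counting suffices: optimal coded matrix multiplication and sharp rigidity thresholds

Claude

*Autonomous unpublished manuscript*

## Abstract

Attach a generic vector to each vertex of a graph and multiply the two vectors along each edge. We prove that these products span a space of the largest possible dimension when the graph satisfies a sharp degree bound, and when it is a dense random graph.

This gives codes for distributed matrix multiplication in which every worker multiplies all pairs of its stored blocks and no result is redundant. By duality, it proves the minimum degree conjecture of Krivelevich, Lew and Michaeli for graph rigidity in every dimension. It also determines exactly the largest dimension in which $G(n,p)$ is rigid, for every fixed $p\in(0,1)$.

## 1. Results

Vectors are *generic* if their coordinates are algebraically independent over the prime field. Let $G=(V,E)$ be a finite simple graph with a generic vector $x_v$ at each vertex. We consider two cases.

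* **Tensor case** (any characteristic). $G$ is bipartite with sides $I,J$. We have $x_u\in F^K$ for $u\in I$ and $x_v\in F^L$ for $v\in J$. The edge $uv$ gives $x_u\otimes x_v$. Put $D=KL$.
* **Symmetric case** (characteristic not 2). All $x_v$ lie in $F^k$. The edge $uv$ gives $x_ux_v\in\operatorname{Sym}^2F^k$. Put $D=\binom{k+1}{2}$.

Let $\operatorname{rk}G$ be the dimension of the span of the edge products. Clearly $\operatorname{rk}G\le\min(|E|,D)$. Describing this rank for all graphs is open and includes the graph rigidity problem [6].

**Theorem 1.** *In the tensor case, suppose that vertices in $I$ have degree at most $b$ and vertices in $J$ have degree at most $a$, where $a,b>0$ and*
$$a/K+b/L\le1 .$$
*Then $\operatorname{rk}G=\min(|E|,D)$.*

**Theorem 2.** *In the symmetric case, if all degrees are at most $(k+1)/2$, then $\operatorname{rk}G=\min(|E|,D)$.*

**Theorem 3.** *Fix $\gamma>0$ and let $\gamma n\le k\le(1-\gamma)n$. Consider the symmetric case with $|V|=n$, or the tensor case with $|I|=|J|=n$ and $K=L=k$. If $E$ is a uniformly random set of exactly $D$ edges, then the edge products form a basis with probability tending to 1 as $n\to\infty$.*

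We abbreviate the last phrase to "whp".

### 1.1 Coded matrix multiplication

In the model of Hasırcıoğlu, Gómez-Vilardebó and Gündüz [1], a matrix $A$ is cut into $K$ row blocks and a matrix $B$ into $L$ column blocks. Worker $i$ stores $a_i$ linear combinations of the former and $b_i$ of the latter. It returns their pairwise products one at a time. The product $AB$ can be linearly decoded exactly when the coefficient tensors of the received results span $F^K\otimes F^L$. The goal is that all $a_ib_i$ products be usable and that the first $KL$ results suffice.

**Previous results.** For $a_i=b_i=1$, polynomial codes [2] and random Khatri–Rao codes [3] reach this goal. The bivariate codes of [1] reach it when each worker has $a_i=1$ or $b_i=L$, or in the transposed situation. Their other codes need up to $KL+(\mu-2)(L/\mu-1)$ results, where $\mu\ge2$ divides $L$ and every worker with $1<a_i<K$ has $b_i=\mu$. All of these bivariate codes prescribe the order of computation.

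**Corollary 4.** *Suppose that $\max_i a_i/K+\max_i b_i/L\le1$. Choose all encoding coefficients independently from a continuous distribution on $\mathbb R$. Almost surely, every set of $KL$ results determines $AB$. Such codes also exist over every sufficiently large finite field.*

The workers may be heterogeneous and may compute in any order. There are no divisibility conditions. In the equal-block experiment of [1], where $K=L=10$, this code meets the authors' lower bound on computation time for all storage sizes up to 10. That is the low-storage range in which they pointed to room for improvement.

**Sharpness.** Suppose two workers have the same $(a,b)$, with $K/2<a<K$ and $L/2<b<L$. Their coefficient spaces must overlap. Under any linear encoding, their products span dimension at most
$$2ab-(2a-K)(2b-L)=KL-2(K-a)(L-b)<\min(2ab,KL).$$
So for equal storage fractions $a/K=b/L<1$, the bound $1/2$ is exact, even if the order is prescribed.

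For unequal fractions, Theorem 1 is sharp to within one block. Take $K-1$ stars with $b$ leaves centred in $I$, and $L-1$ stars with $a$ leaves centred in $J$, all disjoint. A rank-one form annihilates all their products. Yet they have at least $KL$ edges once $\frac{a-1}{K-1}+\frac{b-1}{L-1}>1$.

**Product codes.** Product codes [4] share coded blocks between workers, and [1] discusses their large worst-case overhead. Products of random linear codes were recently shown to achieve erasure capacity, even over $\mathbb F_2$ [5]. Theorem 3 shows that generic square product codes of any constant rate have *zero* overhead: whp a uniformly random set of exactly $KL$ results suffices.

### 1.2 Rigidity

Let $\Gamma$ be a graph with $n\ge d+2$ vertices, $e(\Gamma)$ edges and minimum degree $\delta(\Gamma)$. Put
$$m_d=dn-\tbinom{d+1}{2}.$$
The graph is *$d$-rigid* if its generic bar-and-joint frameworks in $\mathbb R^d$ are rigid. Equivalently, its generic rigidity matrix has the largest possible rank $m_d$ [13]. It is *globally $d$-rigid* if the edge lengths determine a generic framework up to congruence.

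Krivelevich, Lew and Michaeli [7, Conjecture 1] conjectured that $\Gamma$ is $d$-rigid whenever
$$\delta(\Gamma)\ge\max\Big\{\frac{n+d}{2}-1,\ 2d-\frac{d(d+1)}{n}\Big\}.\tag{1}$$
They proved this for $d=O(\sqrt n)$. Jordán, Liu and Villányi [8] proved it for $d\le n/29$ and for $d=2,3$. They also showed that $\delta(\Gamma)\ge n/2+d-1$ always suffices. At the other extreme, Haslegrave, Michaeli and Nixon [9] treated complements of perfect matchings and of 2-factors with no 3- or 4-cycles.

**Corollary 5.**

1. *If $\delta(\Gamma)\ge(n+d)/2-1$, the generic rigidity matrix has rank $\min(e(\Gamma),m_d)$. In particular, the conjecture holds for all $n$ and $d$.*
2. *If $\delta(\Gamma)\ge(n+d-1)/2$, then $\Gamma$ is globally $d$-rigid if and only if $e(\Gamma)>m_d$.*

Both degree bounds are best possible for all $n\ge d+5$. The examples are two cliques of nearly equal size sharing $d-1$ vertices for part 1, and $d$ vertices for part 2.

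For $G(n,p)$ well above the connectivity threshold, Krivelevich, Lew and Michaeli conjectured that the edge count gives the largest dimension of rigidity asymptotically [10]. Peled and Peleg [11] proved this for $p=o(n^{-1/2})$. For dense graphs, the answer was known up to a constant factor [8, 12]. For example, $G(n,1/2)$ was known to be rigid in dimension $(7/32-o(1))n$ [8], against an upper bound of about $0.293n$.

**Corollary 6.** *Fix $\gamma>0$ and let $\gamma n\le d\le(1-\gamma)n$. A uniformly random $n$-vertex graph with $m_d$ edges is whp $d$-rigid. One with $m_d+1$ edges is whp globally $d$-rigid.*

*For fixed $0<p<1$, whp the largest dimension in which $\Gamma=G(n,p)$ is rigid is exactly*
$$\max\{d<n: m_d\le e(\Gamma)\}=\big(1-\sqrt{1-p}+o(1)\big)n .$$

### 1.3 Matrix completion

A set of entries determines a generic complex $m\times n$ matrix of rank $d$ up to finitely many choices exactly when the missing entries give independent tensors, with $K=m-d$ and $L=n-d$ [6, Theorem 1.1(3)].

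Thus Theorem 1 shows that the obvious count of $d(m+n-d)$ entries suffices if each column misses at most $(m-d)/2$ entries and each row misses at most $(n-d)/2$. For $m=n$ and $\gamma n\le d\le(1-\gamma)n$, Theorem 3 shows that exactly $d(2n-d)$ uniformly random entries suffice whp.

### 1.4 Method and scope

If the edge products do not span, a nonzero bilinear form annihilates them. We study the radical of a generic such form. This starting point comes from the work of Schofield on quiver representations [14] and of Belkale on Horn's problem [15], whose framework covers disjoint unions of complete bipartite graphs. It is also related to the stress kernels of Gortler, Healy and Thurston [16].

The main new step is to take leading terms in a second-order deformation identity. For an arbitrary graph, this produces a weighted subgraph whose size measures the rank defect (Proposition 8).

Our codes use random coefficients. We make no claim about numerical conditioning or fast decoding. Theorem 3 does not cover sparse random graphs.

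## 2. A generic annihilating form

We treat both cases together. In the symmetric case put $I=J=V$ and $K=L=k$. Enlarge $F$ to have infinite transcendence degree. Let $W_v$ be the space containing $x_v$, let $\mathcal W=\bigoplus_v W_v$, and let $N(v)$ be the neighbourhood of $v$.

Let $\mathcal B$ be the space of bilinear forms on $F^K\times F^L$, required to be symmetric in the symmetric case. In either case we allow the two arguments to be written in either order. Define
$$\mu_x:\mathcal B\to F^E,\qquad \mu_x(X)_{uv}=X(x_u,x_v).$$
Its rank is $\operatorname{rk}G$. Put $s=|E|-\operatorname{rk}G$.

If $\ker\mu_x=0$, the products span and the conclusions of the three theorems hold. **From now on assume that $\ker\mu_x\ne0$.** Our aim is to show that $s=0$.

Choose a basis of $\ker\mu_x$ over the field generated by the coordinates of $x$. Let $X$ be a combination of this basis with new algebraically independent coefficients. Consider the pairs $(x',X')$ with $\operatorname{rank}\mu_{x'}=\operatorname{rk}G$ and $X'\in\ker\mu_{x'}$. They form a vector bundle over an open subset of affine space, and $(x,X)$ is a generic point of this bundle. Hence:

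**(G)** A polynomial over the prime field that vanishes at $(x,X)$ vanishes at every such pair $(x',X')$, over any extension field.

Let $r\ge1$ be the rank of $X$, and put $\kappa=K-r$ and $\lambda=L-r$. Let $R_v\subseteq W_v$ be the radical of $X$ in $W_v$. Put $P_v=W_v/R_v$, and let $\bar x_v\in P_v$ be the image of $x_v$. The spaces $W_v,R_v,P_v$ depend only on the side containing $v$. For $u\in I$ and $v\in J$, the form $X$ pairs the $r$-dimensional spaces $P_u$ and $P_v$ perfectly. Put
$$w_v=\dim\operatorname{span}\{\bar x_u:u\in N(v)\}.$$

Let $\mathcal B_0\subseteq\mathcal B$ consist of the forms that vanish when both arguments lie in the radicals. Its codimension is
$$D_0=\kappa\lambda\ \text{ in the tensor case},\qquad D_0=\tbinom{\kappa+1}{2}\ \text{ in the symmetric case}.$$

Let $\Phi$ be $\operatorname{End}F^K\times\operatorname{End}F^L$ in the tensor case and $\operatorname{End}F^k$ in the symmetric case. It acts on each $W_v$. For $\varphi\in\Phi$ put $X_\varphi(y,y')=X(\varphi y,y')+X(y,\varphi y')$. We use two facts.

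**(F1)** $\mathcal B_0=\{X_\varphi:\varphi\in\Phi\}$.

**(F2)** If $j\ge1$ and $X+t^jX'+O(t^{j+1})$ has rank at most $r$, then $X'\in\mathcal B_0$.

To see these, choose bases in which $X$ has an invertible upper left $r\times r$ block and is zero elsewhere. Both sides of (F1) consist of the forms whose lower right block is zero. The symmetric case uses division by 2 here. In (F2), the Schur complement must vanish, and its coefficient of $t^j$ is the lower right block of $X'$.

Finally, define
$$\partial:\mathcal W\to F^E,\qquad(\partial z)_{uv}=X(z_u,x_v)+X(x_u,z_v).$$
Note that $\partial(\varphi x)=\mu_x(X_\varphi)$. Let $T\subseteq F^E$ be the annihilator of the image of $\partial$. Explicitly,
$$T=\Big\{\Theta\in F^E:\ \sum_{u\in N(v)}\Theta_{uv}\,\bar x_u=0\ \text{ for all }v\in V\Big\}.\tag{2}$$
For $\Theta\in T$, define a symmetric bilinear form on $\mathcal W$ by
$$B_\Theta(z,z')=\sum_{v\in V}\ \sum_{u\in N(v)}\Theta_{uv}X(z_u,z'_v).$$

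**Lemma 7.**

1. $\mathcal W=\ker\partial+\{\varphi x:\varphi\in\Phi\}$.
2. $\dim T=s+D_0$.
3. $B_\Theta(z,z')=0$ *for all $\Theta\in T$ and $z,z'\in\ker\partial$.*

*Proof.* Fix $z\in\mathcal W$. The matrix $\mu_{x+tz}$ has the same rank over $F(t)$ as at $t=0$, because $x$ is generic. Over the local ring $F[t]_{(t)}$, invertible row and column operations therefore reduce it to an identity block bordered by zeros. So every vector in its kernel modulo $t^j$ is congruent modulo $t^j$ to a vector in its kernel. By (G), every form in that kernel has rank at most $r$.

First lift $X$ with $j=1$, obtaining $X+tX'+O(t^2)$. The coefficient of $t$ in the kernel equation gives
$$\partial z+\mu_x(X')=0 .$$
By (F2) and (F1), $X'=X_\varphi$ for some $\varphi$. Thus $z+\varphi x\in\ker\partial$, which proves part 1. It follows that $\operatorname{im}\partial=\mu_x(\mathcal B_0)$.

If $X'\in\ker\mu_x$, then $X+tX'$ has rank at most $r$ by (G). Hence $\ker\mu_x\subseteq\mathcal B_0$. So $\dim\operatorname{im}\partial=\operatorname{rk}G-D_0$, which proves part 2.

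Now let $z\in\ker\partial$. Then $X$ lies in the kernel of $\mu_{x+tz}$ modulo $t^2$. Lift it to $X+t^2X'+O(t^3)$. Again $X'\in\mathcal B_0$. The coefficient of $t^2$ gives
$$X(z_u,z_v)+X'(x_u,x_v)=0\qquad(uv\in E).$$
Since $\mu_x(X')\in\operatorname{im}\partial$, we obtain $\sum_{uv\in E}\Theta_{uv}X(z_u,z_v)=0$. Polarizing this identity on $\ker\partial$ proves part 3. ∎

**Proposition 8.** *For every linear order on $V$, there are a set $H\subseteq E$ and integers $c_v\ge0$ with the following properties.*

1. $|H|=s+D_0$.
2. *If $uv\in H$, with the endpoints named in either order, then $\bar x_u$ lies in the span of $\{\bar x_{u'}:u'\in N(v),\ u'<u\}$. Consequently $\deg_Hv\le\deg_Gv-w_v$.*
3. *We have $c_v\le w_v$ for all $v$, and $c_u+c_v\ge r$ for all $uv\in H$.*
4. *In the symmetric case, $\sum_Vc_v\le r\kappa$. In the tensor case, $\sum_Vc_v\le r(\kappa+\lambda)$. In that case we also have $\sum_Ic_v\le r\kappa$ if $I$ precedes $J$, and $\sum_Jc_v\le r\lambda$ if $J$ precedes $I$.*

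*Proof.* Number the vertices in order, and give the edge $uv$ weight $2^u+2^v$. These weights are distinct. The *leading edge* of a nonzero $\Theta\in T$ is the heaviest edge in its support. Let $H$ be the set of all leading edges. Gaussian elimination gives $|H|=\dim T$, which proves part 1.

Suppose $uv$ is the leading edge of $\Theta$. Equation (2) at $v$ expresses $\bar x_u$ through earlier neighbours of $v$. Exactly $\deg_Gv-w_v$ neighbours of $v$ can be expressed in this way. This proves part 2.

Let $\Phi_0\subseteq\Phi$ consist of the elements that map each radical into itself. Put
$$S=\ker\partial+\{\varphi x:\varphi\in\Phi_0\}.$$
For $\varphi\in\Phi_0$ and any $z'\in\mathcal W$, equation (2) gives
$$B_\Theta(\varphi x,z')=\sum_vX\Big(\varphi\sum_{u\in N(v)}\Theta_{uv}x_u,\ z'_v\Big)=0 .$$
Together with Lemma 7(3), this shows that every $B_\Theta$ vanishes on $S\times S$. Define
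$$S_v=\{z_v:\ z\in S,\ z_u=0\text{ for all }u<v\},\qquad c_v=\dim W_v-\dim S_v .$$

Suppose $z$ is supported at $v$ and $X(x_u,z_v)=0$ for all $u\in N(v)$. Then $z\in\ker\partial$. These equations impose $w_v$ conditions on $z_v$, so $c_v\le w_v$.

Let $uv$ be the leading edge of $\Theta$. Take $z\in S$ vanishing before $u$, and $z'\in S$ vanishing before $v$. A nonzero term $\Theta_{u'v'}X(z_{u'},z'_{v'})$ of $B_\Theta(z,z')$ must have $u'\ge u$ and $v'\ge v$. As $uv$ is the heaviest edge in the support, this forces $(u',v')=(u,v)$. Hence $X(z_u,z'_v)=0$. Thus a form of rank $r$ vanishes on $S_u\times S_v$, which gives $c_u+c_v\ge r$. This proves part 3.

The sum $\sum_Vc_v$ equals $\dim\mathcal W/S$. By Lemma 7(1), $\Phi/\Phi_0$ maps onto $\mathcal W/S$. The dimension of $\Phi/\Phi_0$ is $r\kappa$ in the symmetric case and $r(\kappa+\lambda)$ in the tensor case.

If $I$ precedes $J$, then $\sum_Ic_v$ is the codimension of the projection of $S$ to $\bigoplus_{v\in I}W_v$. Only the factor $\operatorname{End}F^K$ acts there, so the same argument bounds this codimension by $r\kappa$. The other order is analogous. This proves part 4. ∎

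## 3. Graphs of bounded degree

For $\Delta>0$, the function $g_\Delta(c)=c/(\Delta-c)$ is increasing and convex on $[0,\Delta)$. Suppose that $\deg_Gv\le\Delta$ and that $v$ meets $H$. Proposition 8 gives $1\le\deg_Hv\le\Delta-c_v$, so
$$c_v\ge g_\Delta(c_v)\deg_Hv.\tag{3}$$

### Proof of Theorem 2

Let all degrees be at most $\Delta$. If $H$ is empty, then $s=\kappa=0$. Otherwise, summing (3) and using convexity gives
$$r\kappa\ \ge\sum_{uv\in H}\big(g_\Delta(c_u)+g_\Delta(c_v)\big)\ \ge\ 2|H|\,g_\Delta(r/2)=\frac{2r|H|}{2\Delta-r}.$$
Therefore
$$s+\frac{\kappa(\kappa+1)}2=|H|\le\frac{\kappa(2\Delta-r)}2.\tag{4}$$
For $\Delta=(k+1)/2$, the right side is $\kappa(\kappa+1)/2$. Hence $s=0$. ∎

**Remark 9.** If all degrees are at most $k/2$, the right side of (4) becomes $\kappa^2/2$. This forces $\kappa=0$, so $X$ is nondegenerate.

### Proof of Theorem 1

Enlarge the real numbers $a,b$ so that $a=\theta K$ and $b=(1-\theta)L$, with $0<\theta<1$.

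Suppose first that $\kappa=0$. Order $I$ before $J$. Then $c_u=0$ for all $u\in I$. An edge of $H$ would have an endpoint $v\in J$ with $c_v\ge r=K>a$, which is impossible. So $H$ is empty and $s=0$. The case $\lambda=0$ is the same.

Now let $\kappa,\lambda>0$, and put
$$\alpha=\frac{(1-\theta)\lambda^2}{L},\qquad\beta=\frac{\theta\kappa^2}{K}.$$
Order $I$ first if $\alpha\ge\beta$, and $J$ first otherwise. Proposition 8(4) gives
$$\alpha\sum_Ic_u+\beta\sum_Jc_v\le r(\alpha\kappa+\beta\lambda).\tag{5}$$
The tangent lines to $g_b$ at $(1-\theta)r$ and to $g_a$ at $\theta r$ give
$$\alpha g_b(c)\ge\frac{\alpha r}{\lambda}+c-(1-\theta)r,\qquad
\beta g_a(c)\ge\frac{\beta r}{\kappa}+c-\theta r .$$
Let $uv\in H$ with $u\in I$. Since $c_u+c_v\ge r$,
$$\alpha g_b(c_u)+\beta g_a(c_v)\ge\frac{r(\alpha\kappa+\beta\lambda)}{\kappa\lambda}.$$
Sum over $H$ and apply (3) and (5). This gives $|H|\le\kappa\lambda$. Since $|H|=s+\kappa\lambda$, we obtain $s=0$. ∎

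## 4. Random graphs

We prove the following statement. By Lemma 7(2), it implies Theorem 3.

**Proposition 10.** *In the setting of Theorem 3, let $E$ be uniformly random of size $D$, or of size $D-1$. Whp either $\ker\mu_x=0$, or $T=0$. In the latter case $s=0$ and $X$ is nondegenerate.*

### 4.1 The properties of the random graph

By passing to subsequences, assume that $k/n\to\rho\in(0,1)$. The edge density tends to $q=\rho^2$. Let $e(U,C)$ count the ordered pairs in $U\times C$ that are edges. Whp the following hold.

* **(Q1)** Every degree is $qn+o(n)$.
* **(Q2)** $e(U,C)=q|U||C|+o(n^2)$, uniformly over $U\subseteq I$ and $C\subseteq J$.
* **(Q3)** For some $\zeta=\zeta(\rho)>0$, no $I\times J$ matrix with rank at most $\zeta n$ and at least $(n-k)^2$ nonzero entries vanishes on $E$.

The first two follow from Chernoff bounds and a union bound. For the third we count zero patterns, as in the study of minrank [17]. Over any field, $M$ quadratic polynomials in $M'$ variables have at most $\binom{2M+M'}{M'}$ zero patterns [18]. Factoring a matrix of rank at most $\zeta n$ therefore shows that there are at most $\exp(O(\zeta\log(1/\zeta))n^2)$ possible supports. The random set $E$ avoids a given support of size at least $(n-k)^2$ with probability $\exp(-\Omega_\rho(n^2))$. A small enough $\zeta$ gives (Q3).

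The rest of the proof is deterministic. Suppose that an infinite sequence of graphs satisfies (Q1)–(Q3) and has both $\ker\mu_x\ne0$ and $T\ne0$. Pass to a subsequence on which $r/n\to\tau$.

The matrix $(X(x_u,x_v))_{u\in I,v\in J}$ has rank $r$ and vanishes on $E$. Any $k$ vectors $x_v$ on one side form a basis. Hence each nonzero row or column has more than $n-k$ nonzero entries. By (Q3), $\tau>0$.

### 4.2 Three lemmas

Orthogonality now refers to the pairing induced by $X$. Define
$$Y_v=\{\bar x_u:u\in N(v)\}^\perp\subseteq P_v,\qquad y_v=\dim Y_v=r-w_v .$$

**Lemma 11.** *Suppose $\bar x_u$ lies in the span of $\{\bar x_{u'}:u'\in U\}$, where $U$ is on the same side as $u$ and $u\notin U$. Then $Y_u$ lies in that span. In particular, if $U\subseteq N(v)$, then $Y_u\perp Y_v$.*

*Proof.* Replace $x_u$ by $x_u+tz$, where the image of $z$ in $P_u$ lies in $Y_u$. The form $X$ still annihilates all edge products. By (G), the rank of the functionals $X(x_{u'},\cdot)$ for $u'\in U\cup\{u\}$ cannot increase. So the image of $z$ lies in the stated span. ∎

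We will use the following refinement procedure. Suppose we have a subspace of $P_v$ for each $v$ in a set $C$ on one side, and fix $0<\delta<1$. If some subset of size at least $\delta|C|$ spans a space whose dimension is smaller by more than $\delta n$, replace $C$ by that subset. Repeat this as long as possible. The procedure stops within $1/\delta$ steps, so a constant fraction of $C$ survives. Call the result *$\delta$-robust*: every subset containing at least a $\delta$ fraction of it spans a subspace of codimension at most $\delta n$ in its full span.

**Lemma 12.** *Fix $\eta>0$. Let $C$ be a set of $\Omega(n)$ vertices on one side. For $v\in C$, let $Y'_v\subseteq Y_v$ have dimension at least $\eta n$. Then $\Lambda=\sum_{v\in C}Y'_v$ satisfies*
$$(1-q)\dim\Lambda\ \ge\ \big(\eta+q(1-\rho)-o(1)\big)n .$$

*Proof.* Say $C\subseteq J$. Fix a small $\delta>0$ and make $C$ $\delta$-robust. This can only decrease $\ell=\dim\Lambda$, and we still have $\ell\ge\eta n$.

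Through $X$, regard $\Lambda$ as a space of linear functionals on $F^k$. Choose its reduced echelon basis, which has at most $\ell(k-\ell)$ free entries. For $u\in I$, let $z_u\in F^\ell$ list the values of this basis at $x_u$.

Order $I$. Call an edge $(u,v)$ with $v\in C$ *dependent* if
$$z_u\in\operatorname{span}\{z_{u'}:u'\in N(v),\ u'<u\}.$$
Let $U$ be the set of $u\in I$ with at least $\delta|C|$ dependent edges $(u,v)$.

For $u\in U$, the vector $z_u$ lies in the intersection of the corresponding spans. The corresponding spaces $Y'_v$ all annihilate this intersection. By robustness, its dimension is at most $\delta n$. The intersection is also defined over the field generated by the earlier vectors $z_{u'}$. So adjoining $z_u$ to that field raises the transcendence degree by at most $\delta n$.

Each $x_u$ is recovered polynomially from $z_u$, its own $k-\ell$ non-pivot coordinates, and the echelon basis. The vectors $x_u$, $u\in I$, have $nk$ algebraically independent coordinates. Hence
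$$nk\le\ell(k-\ell)+n(k-\ell)+(n-|U|)\ell+|U|\delta n .$$
It follows that $|U|\le k-\ell+\delta n/\eta$.

For $v\in C$, the vectors $z_u$ with $u\in N(v)$ span dimension at most $\ell-\eta n$. So at most that many edges $(u,v)$ are not dependent. Therefore
$$e(I\setminus U,C)\le|C|(\ell-\eta n)+\delta n|C| .$$
By (Q2),
$$q(n-k+\ell-\delta n/\eta)\le\ell-\eta n+\delta n+o(n).$$
Since $\delta$ was arbitrary, the lemma follows. ∎

**Lemma 13.** *Fix $\eta>0$. Suppose that $\Omega(n^2)$ pairs $(u,v)\in I\times J$ satisfy $y_u,y_v\ge\eta n$ and $Y_u\perp Y_v$. Then*
$$(1-q)\tau\ge2\eta+2q(1-\rho).$$

*Proof.* Suppose there are at least $cn^2$ such pairs, and fix $0<\delta<\min(c/4,\eta)$. At least $cn/2$ vertices $v$ lie in at least $cn/2$ pairs each. Refine this set to a $\delta$-robust set $C$, and put $\Lambda=\sum_{v\in C}Y_v$.

At least $cn/4$ vertices $u$ are paired with at least $\delta|C|$ members of $C$. For each such $u$, the space $Y_u$ is orthogonal to a subspace of codimension at most $\delta n$ in $\Lambda$. Thus
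$$\dim(Y_u\cap\Lambda^\perp)\ge(\eta-\delta)n .$$
Apply Lemma 12 to the spaces $Y_v\subseteq\Lambda$ and to the spaces $Y_u\cap\Lambda^\perp\subseteq\Lambda^\perp$. Add the two bounds, use $\dim\Lambda+\dim\Lambda^\perp=r$, and let $\delta\to0$. ∎

### 4.3 The case $\tau>q$

By (Q1), $y_v\ge(\tau-q-o(1))n$ for every $v$. Take a nonzero $\Theta\in T$ and an edge $uv$ in its support. Apply Lemma 11 to equation (2) at $v$. It shows that $Y_u\perp Y_v$, and that more than $y_u$ edges of the support meet $v$.

So every vertex meeting the support has degree $\Omega(n)$ in it. The support therefore has $\Omega(n^2)$ edges. Lemma 13 applies for every $0<\eta<\tau-q$ and gives
$$(1-q)\tau\ge2(\tau-q)+2q(1-\rho).$$
This says that $2q\rho\ge(1+q)\tau$. Since $\tau>q$, we get $2\rho>1+\rho^2$, a contradiction.

### 4.4 The case $0<\tau\le q$

Put $\sigma=(1-q)\tau$ and $\sigma_0=q(1-\rho)$. Then
$$\sigma\le(1+\rho)\sigma_0<2\sigma_0.\tag{6}$$
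Fix $\varepsilon>0$ with
$$4\varepsilon<(1-\rho)^2\min\{\tau,\ \rho(\rho-\tau)\}.$$
Call a vertex *large* if $y_v\ge\varepsilon n$. By (6) and Lemma 13, only $o(n^2)$ pairs of large vertices in $I\times J$ satisfy $Y_u\perp Y_v$.

On each side, take the $\lceil\varepsilon n\rceil$-th largest value of $y_v$. Let $y^*$ be the greater of these two values. Exchanging the sides if necessary, assume that it comes from $I$.

Apply Proposition 8 with the large vertices ordered first. Let $J_0$ be the set of $v\in J$ for which $\bar x_v$ lies in the span of the earlier vectors from $J$. Then $|J_0|=n-r$. Let $\nu$ be the number of large vertices in $J_0$. We will obtain incompatible bounds on $\nu y^*$.

**Lower bound.** By Proposition 8(2), every vertex of $J$ that meets $H$ lies in $J_0$. In both the tensor and the symmetric case,
$$(k-r)^2\le\sum_{v\in J}\deg_Hv\le\sum_{v\in J_0}(\deg_Gv-r+y_v).$$
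We have the identity $(\rho-\tau)^2-(1-\tau)(q-\tau)=\tau(1-\rho)^2$. So (Q1) gives
$$\sum_{v\in J_0}y_v\ge\big(\tau(1-\rho)^2-o(1)\big)n^2 .$$
Vertices that are not large contribute at most $\varepsilon n^2$ to this sum. So do the vertices with $y_v>y^*$. Hence
$$\nu y^*\ge\big(\tau(1-\rho)^2-2\varepsilon-o(1)\big)n^2.\tag{7}$$
In particular, $\nu$ and $y^*$ are both at least $\varepsilon n$ for large $n$.

**Upper bound.** Consider the vectors $\bar x_v$ of the large vertices of $J$. Their linear relations form a space of dimension $\nu$. Let $C$ be the set of vertices that occur in some such relation. Put
$$\Lambda=\operatorname{span}\{\bar x_v:v\in C\},\qquad\ell=\dim\Lambda .$$
Then $|C|=\ell+\nu$. Lemma 11 gives $Y_v\subseteq\Lambda$ for every $v\in C$.

By Lemma 12, $(1-q)\ell\ge(\sigma_0-o(1))n$. Thus
$$(1-q)\dim\Lambda^\perp\le(\sigma-\sigma_0+o(1))n,$$
and $\sigma-\sigma_0<\sigma_0$ by (6). A second use of Lemma 12 shows that, for each fixed $\delta>0$, only $o(n)$ vertices $u\in I$ have $\dim(Y_u\cap\Lambda^\perp)\ge\delta n$.

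At least $\varepsilon n$ vertices $u\in I$ have $y_u\ge y^*$, and all of them are large. We can choose one of them such that:

* $\dim(Y_u\cap\Lambda^\perp)=o(n)$, by the preceding paragraph;
* $|N(u)\cap C|=q|C|+o(n)$, by (Q2);
* only $o(n)$ vertices $v\in C$ satisfy $Y_u\perp Y_v$, since such pairs of large vertices are rare.

Discard these last vertices from $N(u)\cap C$. By Lemma 11, the remaining vectors $\bar x_v$ are linearly independent. They lie in $\Lambda\cap Y_u^\perp$, whose dimension is
$$\ell-y_u+\dim(Y_u\cap\Lambda^\perp).$$
Therefore $q(\ell+\nu)\le\ell-y^*+o(n)$. Since $\ell\le r$, this gives
$$q\nu\le\sigma n-y^*+o(n).$$

Finally, apply Lemma 12 to the spaces $Y_u$ with $u\in I$ and $y_u\ge y^*$. Their span has dimension at most $r$, so $y^*\le(\sigma-\sigma_0+o(1))n$.

The function $t(\sigma-t)$ increases for $t\le\sigma/2$, and $\sigma-\sigma_0<\sigma/2$. Hence
$$\frac{\nu y^*}{n^2}\le\frac{(\sigma-\sigma_0)\sigma_0}{q}+o(1)
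=(1-\rho)^2\big(\tau-\rho(\rho-\tau)\big)+o(1).$$
By the choice of $\varepsilon$, this contradicts (7). Proposition 10 and Theorem 3 follow. ∎

## 5. Proofs of the corollaries

### Corollary 4

A coded block of $A$ has a coefficient vector in $F^K$, and a coded block of $B$ has one in $F^L$. Their product is a combination of the block products $A_iB_j$, with coefficients given by the tensor product of the two vectors.

The available results are the edges of the disjoint union of the graphs $K_{a_i,b_i}$. Every set of $KL$ edges satisfies the hypothesis of Theorem 1. Its decoding determinant is therefore a nonzero polynomial in the encoding coefficients, in every characteristic. The product of these finitely many polynomials is almost surely nonzero over $\mathbb R$. It is also nonzero at some point over any sufficiently large finite field. ∎

### From products to rigidity

The following duality is known [6]. We include the short argument.

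Let $G$ be the complement of $\Gamma$ and put $k=n-d-1$. Then $\binom n2-D=m_d$. Take generic real vectors $x_v\in\mathbb R^k$. Any $k$ of them form a basis, so they satisfy a linear relation with no zero coefficient. Rescale them so that $\sum_vx_v=0$. This does not change $\ker\mu_x$.

The linear relations among the $x_v$ now have a basis $\mathbf 1,f_1,\dots,f_d\in\mathbb R^V$. This defines a framework $f:V\to\mathbb R^d$.

The row dependencies of the rigidity matrix of $(\Gamma,f)$ correspond to its *stress matrices*. These are the symmetric $V\times V$ matrices that annihilate $\mathbf 1,f_1,\dots,f_d$ and vanish on the edges of $G$. They are exactly the matrices $(X(x_u,x_v))$ with $X\in\ker\mu_x$, and each has the same rank as the corresponding $X$. So the rigidity matrix has rank
$$e(\Gamma)-D+\operatorname{rk}G .$$
If $\operatorname{rk}G=\min(|E|,D)$, this equals $\min(m_d,e(\Gamma))$. That is the largest possible value, so it is also the generic rank.

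We also use two published results for $n\ge d+2$.

* If some framework of $\Gamma$ in $\mathbb R^d$ has a rigidity matrix of rank $m_d$ and a stress matrix of rank $n-d-1$, then $\Gamma$ is globally $d$-rigid (Connelly and Whiteley [19]).
* A globally $d$-rigid graph remains $d$-rigid after the deletion of any edge (Hendrickson [20]). In particular, it has more than $m_d$ edges.

### Corollary 5

The condition $\delta(\Gamma)\ge(n+d)/2-1$ says that $G$ has maximum degree at most $(k+1)/2$. Theorem 2 gives the rank formula. The second term of (1) ensures that $e(\Gamma)\ge m_d$, so the conjecture follows. In the remaining case $n=d+1$, condition (1) forces $\Gamma$ to be complete.

The condition $\delta(\Gamma)\ge(n+d-1)/2$ says that $G$ has maximum degree at most $k/2$. If $e(\Gamma)>m_d$, then $|E|<D$, so $\ker\mu_x\ne0$. By Remark 9, this kernel contains a form of rank $k=n-d-1$, which can be taken real. The two quoted results give part 2. ∎

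### Corollary 6

A graph with $m_d$ or $m_d+1$ edges has a complement with $D$ or $D-1$ edges, respectively. The first two assertions follow from Proposition 10, the duality above, and [19].

For $\Gamma=G(n,p)$, condition on $e(\Gamma)$, and let $d<n$ be maximal with $m_d\le e(\Gamma)$. Whp $d=(1-\sqrt{1-p}+o(1))n$. A uniformly chosen set of $m_d$ edges of $\Gamma$ is a uniformly random graph with $m_d$ edges, so it is whp $d$-rigid. The edge count excludes rigidity in any larger dimension. ∎
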